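\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\PP{\mathbb P}
\def\EE{\mathbb E}
\def\cE{\mathcal E}
\def\cX{\mathcal X}
\def\cS{\mathcal S}
\def\eps{\varepsilon}
\def\p{\partial}
\def\lan{\langle}
\def\ran{\rangle}
\def\am{\mathfrak a}
\DeclareMathOperator{\dv}{div}

\title[Energy cascade in the Klein--Gordon equation]{On weak anomalous dissipation and the energy cascade in the damped/driven cubic Klein--Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
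We consider stationary solutions of the equation
\[
u_{tt}+(1-\Delta)u+u^3+\nu(1-\Delta)u_t=\eta(t,x),\quad x\in\T^n,\quad n\le3,
\]
where the random force $\eta$ is white in time and independent of $\nu$. Without the cubic term their mean energy is of order $\nu^{-1}$. We prove that for a class of smooth non-degenerate forces, including space-homogeneous ones, it is at most $\nu^{-2/3-o(1)}$ as $\nu\to0$. For odd solutions, driven by any odd force, it is at most $C\nu^{-4/5}$. Thus the weak anomalous dissipation, which usually is postulated, holds for this equation. As a consequence we get, unconditionally, that the energy flux is constant on an inertial range which grows as a power of $1/\nu$, and an analogue of Kolmogorov's $4/5$-law.
\end{abstract}

\maketitle

\section{Introduction}

This work deals with the damped/driven cubic Klein--Gordon equation
\begin{equation}\label{eq}
u_{tt}+Lu+u^3+\nu Lu_t=\eta(t,x),\qquad L=1-\Delta,\quad x\in\T^n=\R^n/2\pi\Z^n,
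\end{equation}
where $u$ is real, $n\in\{1,2,3\}$ and $0<\nu\le1$ is the viscosity. The torus carries the normalised Lebesgue measure, $\lan\cdot,\cdot\ran$ and $\|\cdot\|$ are the corresponding $L^2$-scalar product and norm, and $H^m$ is the Sobolev space with the norm $\|u\|_m=\|L^{m/2}u\|$. Let $e_0=1$, $e_l(x)=\sqrt2\cos lx$ and $e_{-l}(x)=\sqrt2\sin lx$ for $l\ge1$. The functions
\[
\varphi_k(x)=e_{k_1}(x_1)\cdots e_{k_n}(x_n),\qquad k\in\Z^n,
\]
form an orthonormal basis, and $L\varphi_k=\lambda_k\varphi_k$ with $\lambda_k=1+|k|^2$. We write $u_k=\lan u,\varphi_k\ran$ and denote by $P_N$ the projection on the modes $|k|\le N$. The force is
\[
\eta=\frac{\p\xi}{\p t},\qquad \xi(t,x)=\sum_{k\in\Z^n}b_k\beta_k(t)\varphi_k(x),
\]
where $\beta_k$ are independent standard Brownian motions and $b_k\in\R$. We set
\[
B_m=\sum_k\lambda_k^mb_k^2,\qquad \eps=\tfrac12B_0,
\]
and assume that $0<B_1<\infty$. If $b_k$ depends only on $|k_1|,\dots,|k_n|$, the force is homogeneous in $x$.

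Everywhere $v=u_t$. The energy of a solution is
\[
\cE=\tfrac12\|v\|^2+\tfrac12\|u\|_1^2+\tfrac14\int u^4dx .
\]
Eq.~\eqref{eq} has statistically stationary solutions, and each of them satisfies
\begin{equation}\label{balance}
\nu\,\EE\|v\|_1^2=\eps,\qquad \EE\,\cE\le\EE\|v\|^2\le2\,\EE\,\cE
\end{equation}
(see Section~\ref{s_est}). So $\eps$ is the rate at which the energy is injected and dissipated, and $\EE\,\cE\le\eps\nu^{-1}$. For the linear equation this order is exact, since there the energy is dissipated by the modes which receive it. The theory of wave turbulence \cite{ZLF} rests on the belief that a nonlinearity carries the energy to high frequencies, where it is dissipated much faster. In terms of stationary solutions this means that
\begin{equation}\label{wad}
\nu\,\EE\,\cE\to0\quad\text{as}\quad\nu\to0 .
\end{equation}
Relation \eqref{wad} is called \emph{weak anomalous dissipation}. It was introduced by Bedrossian, Coti Zelati, Punshon-Smith and Weber \cite{BCPW} for the 3d Navier--Stokes system. They derived from it the $4/5$-law and left its validity as an open problem. Bedrossian \cite{Bed} then put stationary wave turbulence in the same framework, and obtained flux laws for the nonlinear Schr\"odinger equation under hypotheses of this kind.

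Our goal is to prove \eqref{wad}, with a rate, for the wave system \eqref{eq}. Some condition on the force is necessary. Indeed, if $b_k=0$ for all $k\ne0$, then there is an $x$-independent stationary solution, and for it $\nu\EE\|v\|^2=\eps$. We measure the degeneracy of the force by the quantity
\begin{equation}\label{Theta}
\Theta_\nu=\log\frac2\nu+\max_{1\le j\le1/\nu}\log_+\frac1{b_j^*},\qquad b_j^*=\max_{\pm}|b_{(\pm j,0,\dots,0)}| .
\end{equation}

\begin{theorem}\label{t_main}
Every stationary solution of \eqref{eq} satisfies
\begin{equation}\label{main}
\EE\,\cE\le C\,\Theta_\nu^{25}\,\nu^{-2/3},
\end{equation}
where $C$ depends only on an upper bound for $B_0$. In particular, if
\begin{equation}\label{nondeg}
b_j^*\ge c\,e^{-j^\alpha}\quad\forall j\ge1,\qquad\text{with some }c>0,\ \ 0<\alpha<\tfrac1{75},
\end{equation}
then $\EE\,\cE\le C'\nu^{-2/3-25\alpha}$, and \eqref{wad} holds.
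\end{theorem}

Any smooth force can be made to satisfy \eqref{nondeg} by a perturbation which is arbitrarily small in $C^\infty$. For the smooth homogeneous force with $b_k=\exp(-\log^2(2+|k|))$ the r.h.s.\ of \eqref{main} is at most $\nu^{-2/3}$ times a power of $\log(2/\nu)$. Since $C$ depends only on $B_0$, the force may also depend on $\nu$. For example, \eqref{wad} holds if a force with finitely many modes is supplemented by a noise with coefficients $\exp(-\nu^{-1/100})$ on the remaining modes with $|k|\le1/\nu$.

Now let the force be odd in $x_1$, that is, $b_k=0$ for $k_1\ge0$. Then \eqref{eq} has stationary solutions which are odd in $x_1$. They satisfy the Dirichlet condition at $x_1=0$ and $x_1=\pi$. In this case no non-degeneracy is needed, and the force may consist of a single mode.

\begin{theorem}\label{t_odd}
If the force and a stationary solution are odd in $x_1$, then $\EE\,\cE\le C\nu^{-4/5}$, where $C$ depends only on an upper bound for $B_0$.
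\end{theorem}

The anomaly is indeed only a weak one:

\begin{proposition}\label{p_low}
For a fixed force and any family of stationary solutions, $\EE\,\cE\to\infty$ as $\nu\to0$.
\end{proposition}

To state the consequences we define the space-scale of a stationary solution and the energy flux through a wave number $N$:
\[
l_\nu=\Big(\frac{\EE\|v\|^2}{\EE\|v\|_1^2}\Big)^{1/2},\qquad \Pi(N)=\EE\lan u^3,P_Nv\ran .
\]
The latter is the mean rate at which the nonlinearity takes energy out of the modes $|k|\le N$. Its counterpart in the physical space is the structure function
\[
\cS(l)=\frac1{|D_l|}\int_{D_l}\EE\int_{\T^n}\big(u^3(x+z)-u^3(x)\big)\big(v(x+z)-v(x)\big)\,dx\,dz,
\]
where $D_l$ is the ball $\{|z|<l\}\subset\R^n$.

\begin{corollary}\label{c_flux}
Let the force be fixed. Set $\varkappa=(1-75\alpha)/6$ if \eqref{nondeg} holds, and $\varkappa=1/10$ in the setting of Theorem~\ref{t_odd}. Then $l_\nu\le C\nu^\varkappa$, and for $N\ge1$, $0<l\le1$,
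\begin{align}
|\Pi(N)-\eps|&\le C\big(N^{-2}+N^2\nu^{2\varkappa}\big),\label{flux}\\
|\cS(l)+2\eps|&\le C\big(l^2+l^{-1}\nu^{\varkappa}\big).\label{law}
\end{align}
Moreover, $\EE\|v\|_m^2\ge c_m\nu^{-1-2\varkappa(m-1)}$ for each $m\ge1$. The constants depend on the force, but not on $\nu$, $N$ and $l$.
\end{corollary}

So asymptotically all the injected energy passes through every wave number of the inertial range $1\ll N\ll\nu^{-\varkappa}$. The relation $\cS(l)\approx-2\eps$, valid for $\nu^\varkappa\ll l\ll1$, plays for eq.~\eqref{eq} the role of the $4/5$-law. Relations of this type are known in physics as constant flux relations, see \cite{CRZ}. To derive them from \eqref{wad} we follow \cite{BCPW}. That step is easy, and the substance of the present work is the proof of \eqref{wad}.

Weak anomalous dissipation is known for passive scalars \cite{BCG,BBP}, and stronger results are available for the Burgers equation \cite{BK} and for a shell model \cite{FGV}. For the nonlinear equations treated in \cite{BCPW,Bed}, and in the recent work \cite{LLW}, it remains an assumption. Rigorous results on damped/driven waves concern the weakly nonlinear kinetic limit \cite{DK,GH}, cascade solutions of the kinetic equation \cite{CDG,Wang}, and finite-dimensional models \cite{HLNS}. Eq.~\eqref{eq} with the force multiplied by $\sqrt\nu$ was studied by Sy \cite{Sy} in order to construct invariant measures for the Klein--Gordon equation, and estimates like those of Section~\ref{s_est} appear there. We are not aware of an earlier proof of \eqref{wad}, or of a flux law, for a nonlinear wave equation in dimension two or three with a $\nu$-independent force.

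The proofs are based on the idea which Huang and Kuksin \cite{HK}, following Kuksin \cite{K99}, used to bound from below the Sobolev norms of solutions for the equation $u_t-\nu\Delta u+i|u|^2u=\sqrt\nu\,\eta$. If the derivatives of a solution are too small, then for a long time the solution follows, at each $x$, the ODE obtained by dropping the Laplacian and the force. The frequency of this ODE depends on the amplitude, so the phases at different points drift apart and the derivatives become large. The mechanism fails for some degenerate states (in \cite{HK}, those close to zero), and one uses the noise to show that these are improbable.

In our case the ODE is $u_{tt}+u^3=0$. For odd solutions the drift of the phases is captured by the balance of momentum, which gives Theorem~\ref{t_odd}. On the torus nothing makes the amplitude depend on $x$, so new degenerate states appear: synchronous oscillations of a large amplitude $A$. They are parametrically unstable at wave numbers of order $A$. This resonance is well known in cosmology \cite{GKLS}, where simulations show that it is followed by turbulence \cite{MT}. We prove that an exponentially weak noise suffices to trigger it, locally in space and whatever the solution does elsewhere. It follows that, up to powers of $\Theta_\nu$, the amplitude $A$ costs dissipation at the rate $\nu A^6$. Since the energy density is of order $A^4$, this leads to the exponent $2/3$.

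We do not know whether the exponents $2/3$ and $4/5$ are optimal, and did not try to optimise the numbers $25$ and $1/75$. The case of a $\nu$-independent homogeneous force with finitely many modes is not covered by our results.

The plan is as follows. Section~\ref{s_est} contains the a priori estimates. In Section~\ref{s_inst} we prove a deterministic statement on the instability of synchronous oscillations, and in Section~\ref{s_main} derive from it Theorem~\ref{t_main}. Theorem~\ref{t_odd} is proved in Section~\ref{s_odd}, and Corollary~\ref{c_flux} and Proposition~\ref{p_low} in Section~\ref{s_flux}. Facts about the Lam\'e equation are collected in Appendix~\ref{app}.

Unless we say otherwise, $C$ and $c$ denote positive constants, independent of $\nu$ and of the solution.

\section{Stationary solutions and a priori estimates}\label{s_est}

We regard \eqref{eq} as an equation for $(u,v)$ in the space $\cX=H^1\times H^0$. Its linear part generates a contraction semigroup in $\cX$. As $H^1\subset L^6$, the map $u\mapsto u^3$ from $H^1$ to $H^0$ is Lipschitz on bounded sets. So the Cauchy problem has a unique local solution with continuous trajectories in $\cX$, which depends continuously on the initial data (see \cite{DZ}). Applying It\^o's formula to the Fourier coefficients we get
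\begin{align}
\tfrac12\,d(v_k^2+\lambda_ku_k^2)&=\big(\tfrac12b_k^2-\nu\lambda_kv_k^2-v_k(u^3)_k\big)dt+b_kv_k\,d\beta_k,\label{ito1}\\
d\big(u_kv_k+\tfrac12\nu\lambda_ku_k^2\big)&=\big(v_k^2-\lambda_ku_k^2-u_k(u^3)_k\big)dt+b_ku_k\,d\beta_k.\label{ito2}
\end{align}
Summation of \eqref{ito1} shows that $v$ is locally square-integrable in time with values in $H^1$, and
\begin{equation}\label{energy}
d\cE=(\eps-\nu\|v\|_1^2)\,dt+\lan v,d\xi\ran .
\end{equation}
Let $F=\cE+\frac\nu2\lan u,v\ran+\frac{\nu^2}4\|u\|_1^2$. Then $\frac12\cE\le F\le2\cE$. By \eqref{ito2} and \eqref{energy} the drift of $F$ is at most $\eps-\nu\cE\le\eps-\nu F/2$, and its quadratic variation grows at a rate at most $CF$. So for an integer $p\ge1$ the drift of $F^p$ is at most $-\frac\nu4F^p+C_p\nu^{1-p}$. Hence the solutions are global, define a Feller process in $\cX$, and for non-random initial data satisfy
\begin{equation}\label{lyap}
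\EE F(t)^p\le e^{-\nu t/4}F(0)^p+C_p\nu^{-p}.
\end{equation}

A \emph{stationary solution} is a solution whose initial value is independent of $\xi$ and is distributed as a stationary measure of this process. To see that such solutions exist, take non-random data in $H^2\times H^0$, multiply \eqref{ito2} by $\lambda_k$ and sum over $|k|\le N$. We have
\begin{equation}\label{young}
|\lambda_ku_k(u^3)_k|\le\tfrac12\lambda_k^2u_k^2+\tfrac12(u^3)_k^2,\qquad\|u^3\|^2\le C\cE^3,
\end{equation}
and $\lambda_ku_kv_k+\frac12\nu\lambda_k^2u_k^2\ge-v_k^2/(2\nu)$. Letting $N\to\infty$ and using \eqref{energy}, \eqref{lyap}, we find that
\[
\EE\int_0^t\big(\|u\|_2^2+\|v\|_1^2\big)ds\le C(1+t),
\]
where now $C$ depends on $\nu$ and on the data. So the time-averaged laws of the solution are tight in $\cX$, and by the Krylov--Bogolyubov argument their limit points are stationary measures. Starting from zero we get a homogeneous stationary solution if the force is homogeneous, and an odd one if it is odd.

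\begin{lemma}\label{l_apr}
Every stationary solution satisfies \eqref{balance} and
\begin{gather}
\EE\,\cE^p\le C_p\nu^{-p},\quad p\ge1,\label{mom}\\
\EE\,v_k(u^3)_k=\tfrac12b_k^2-\nu\lambda_k\EE v_k^2,\label{mode}\\
\EE\|v\|^2=\EE\|u\|_1^2+\EE\int u^4dx,\label{virial}\\
\EE\Big(\|v\|_1^2+\|u\|_2^2+\|u^2\|_1^2+\int|\nabla u|^3dx\Big)\le C\nu^{-1}.\label{diss}
\end{gather}
The constants depend only on an upper bound for $B_0$.
\end{lemma}

\begin{proof}
By stationarity and \eqref{lyap}, for any $K>0$,
\[
\EE(F^p\wedge K)\le\EE\big((e^{-\nu t/4}F^p+C_p\nu^{-p})\wedge K\big).
\]
Sending $t\to\infty$ and then $K\to\infty$ we get \eqref{mom} for integer $p$, and hence for all $p\ge1$. So we may take expectations in \eqref{ito1}--\eqref{energy}. This gives \eqref{mode}, the first relation in \eqref{balance}, and
\begin{equation}\label{vir_k}
\EE v_k^2=\lambda_k\EE u_k^2+\EE\,u_k(u^3)_k .
\end{equation}
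The sum of these equalities is \eqref{virial}, which implies the second relation in \eqref{balance}.

Now multiply \eqref{vir_k} by $\lambda_k$. Due to \eqref{young} and \eqref{mom} we see first that $\EE\|u\|_2^2<\infty$, and then that
\[
\EE\|u\|_2^2+\EE\int\big(u^4+3u^2|\nabla u|^2\big)dx=\EE\|v\|_1^2=\eps\nu^{-1}.
\]
Since
\[
\int|\nabla u|^3dx=-\int u\dv(|\nabla u|\nabla u)\,dx\le C\|u\nabla u\|\,\|u\|_2,
\]
the estimate \eqref{diss} follows.
\end{proof}

\begin{remark}
By \eqref{lyap} the energy is uniformly integrable with respect to the time-averaged laws above. So the bound \eqref{main} also holds for $\limsup_{t\to\infty}t^{-1}\int_0^t\EE\,\cE(s)\,ds$, for any solution with non-random initial data in $H^2\times H^0$. The same applies to Theorem~\ref{t_odd} if the data are odd.
\end{remark}

\section{Instability of synchronous oscillations}\label{s_inst}

This section is deterministic, and all constants in it are absolute. Let $Q$ solve
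\[
Q''+Q^3=0,\qquad Q(0)=1,\quad Q'(0)=0 .
\]
Then $2Q'^2+Q^4=1$. We denote the least period of $Q$ by $2T$, so that $Q(s+T)=-Q(s)$. The map
\begin{equation}\label{aa}
(a,\theta)\mapsto(q,p)=\big(aQ(\theta),a^2Q'(\theta)\big)
\end{equation}
has Jacobian $-a^2$ and is a diffeomorphism of $(0,\infty)\times(\R/2T\Z)$ onto $\R^2\setminus\{0\}$. We call $a=(2p^2+q^4)^{1/4}$ the \emph{amplitude}. In these coordinates the system $q'=p$, $p'=-q^3$ reads $a'=0$, $\theta'=a$.

Linearising the equation $q_{ss}-\Delta q+q^3=0$ at $Q(s)$, for a wave number $\kappa\ge0$ we get the Lam\'e equation
\begin{equation}\label{lame}
z''+(\kappa^2+3Q^2)z=0 .
\end{equation}
Let $e^{\gamma(\kappa)T}$ be the spectral radius of its monodromy matrix over the period $T$. The next two lemmas are proved in Appendix~\ref{app}. The first of them is known, see \cite{GKLS}.

\begin{lemma}\label{l_lame}
The function $\gamma(\kappa)$ attains its maximum $\gamma_*>0$ at a point $\kappa_*>0$.
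\end{lemma}

For $a\in[1,2]$ and $\theta\in[0,2T)$ we set
\[
U(s)=aQ(as+\theta),\qquad\gamma=a\gamma_*,\qquad\kappa_a=a\kappa_* .
\]
For a function $w(s,y)$ and a domain $O\subset\R^n$ we denote
\[
[w(s)]_O^2=\int_O\big(w^2+|\nabla w|^2+w_s^2\big)dy,\qquad[w]=[w]_{\R^n},
\]
and write $|\cdot|_2$ for the norm of $L^2(\R^n)$. A \emph{solution} of a wave equation in $(0,S)\times O$ means a weak solution with $w\in C([0,S];H^1(O))$ and $w_s\in C([0,S];L^2(O))\cap L^2(0,S;H^1(O))$.

\begin{lemma}\label{l_lin}
The following holds uniformly in $a$ and $\theta$.
\begin{enumerate}
\item There is a function $G=G_{a,\theta}\in L^2(\R_+)$ of unit norm, supported by $[0,1]$, such that the solution of
\[
Z''+(\kappa_a^2+3U^2)Z=G,\qquad Z(0)=Z'(0)=0,
\]
satisfies $|Z|+|Z'|\le Ce^{\gamma s}$ for $s\ge0$, and $|Z|+|Z'|\ge ce^{\gamma s}$ for $s\ge1$.
\item Let $S\ge1$, $0<\mu\le1/S$, and let $z$ be a solution in $(0,S)\times\R^n$ of
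\begin{equation}\label{lin}
z_{ss}-\Delta z+3U^2z-\mu\Delta z_s=f+\mu\dv g,\qquad z(0)=z_s(0)=0 .
\end{equation}
Then
\[
\sup_{s\le S}e^{-2\gamma s}[z(s)]^2\le CS\int_0^Se^{-2\gamma s}\big(|f|_2^2+|g|_2^2\big)ds .
\]
\end{enumerate}
\end{lemma}

We need a local version of the growth in (1), which is stable under perturbations of the potential. For a large parameter $\Theta$ and a small constant $c_1\in(0,1)$ we set
\begin{equation}\label{par}
S=1+8\Theta/\gamma_*,\qquad h=c_1/S,\qquad R=20\,\Theta/h .
\end{equation}

\begin{proposition}\label{p_inst}
There are absolute constants $c_1$ and $\Theta_0$ with the following property. Let $\Theta\ge\Theta_0$, $0<\mu\le h$, $A\ge1/h$, $|\kappa-\kappa_a|\le h$ and $\sigma,\phi\in\R$. Let $w$ be a solution in $(0,S)\times D_R$ of
\begin{equation}\label{w_eq}
w_{ss}+(A^{-2}-\Delta)(w+\mu w_s)+Vw=\sigma G(s)\cos(\kappa y_1+\phi),\quad w(0)=w_s(0)=0,
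\end{equation}
and assume that
\begin{equation}\label{w_hyp}
\sup_{s\le S}\|V(s,\cdot)-3U^2(s)\|_{L^3(D_R)}\le h,\qquad\int_0^S[w]_{D_R}^2\,ds\le e^{\Theta}.
\end{equation}
Then $|\sigma|<e^{-7\Theta}$.
\end{proposition}

Note that no boundary condition is imposed on $\p D_R$.

\begin{proof}
Suppose that $|\sigma|\ge e^{-7\Theta}$ and set $W=w/\sigma$. Then
\begin{equation}\label{W_up}
\int_0^S[W]_{D_R}^2\,ds\le e^{15\Theta}.
\end{equation}
We will show that $W$ grows too fast for this to be true. The constants $C$ and $c$ in this proof do not depend on $c_1$.
\smallskip

\noindent\textbf{Step 1} (localisation). Let $W^0=Z(s)\cos(\kappa y_1+\phi)$ and $r=W-W^0$. Then $r$ has zero initial data and
\[
r_{ss}-\Delta r+3U^2r-\mu\Delta r_s=f_0,
\]
where
\[
f_0=-(V-3U^2+A^{-2})W-\mu A^{-2}W_s-(\kappa^2-\kappa_a^2)W^0-\mu\kappa^2W^0_s .
\]
Fix a radial function $\chi\in C_0^\infty(D_1)$ such that $0\le\chi\le1$ and $\chi=1$ on $D_{1/2}$. Consider the weight
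\[
\psi(y)=\chi(y/R)\exp\big(-(1+h^2|y|^2)^{1/2}\big).
\]
The derivatives of $\chi(y/R)$ vanish for $|y|<R/2$, and $hR/2=10\Theta$. Therefore
\begin{equation}\label{psi}
|\nabla\psi|+|\Delta\psi|\le Ch\psi+Ce^{-10\Theta}\,\mathbb I_{D_R}.
\end{equation}
Besides, $|\nabla\psi|\le Che^{-h|y|}$, and $\psi\ge c$ on $D_{1/h}$. So for large $\Theta$
\begin{equation}\label{psi2}
|\nabla\psi|_2\le Ch|\psi|_2,\qquad|\psi|_2\ge1 .
\end{equation}
The function $z=\psi r$, extended by zero, solves \eqref{lin} with
\[
f=\psi f_0-2\nabla\psi\cdot\nabla r-r\Delta\psi+\mu r_s\Delta\psi,\qquad g=-2r_s\nabla\psi .
\]

\noindent\textbf{Step 2} (the remainder). By Lemma~\ref{l_lin}\,(1) and \eqref{psi2}, $[\psi W^0]\le Ce^{\gamma s}|\psi|_2$. Using \eqref{w_hyp} and the embedding $H^1(\R^n)\subset L^6(\R^n)$ we get
\[
|\psi f_0|_2\le Ch\big([\psi W]+[\psi W^0]\big)\le Ch\big([z]+e^{\gamma s}|\psi|_2\big).
\]
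To the other terms we apply \eqref{psi}, noting that $\psi\nabla r=\nabla z-r\nabla\psi$. Altogether,
\[
|f|_2+|g|_2\le Ch\big([z]+e^{\gamma s}|\psi|_2\big)+Ce^{-10\Theta}[r]_{D_R}.
\]
Let $M=\sup_{s\le S}e^{-\gamma s}[z(s)]$, which is finite. Due to \eqref{W_up},
\[
\int_0^Se^{-2\gamma s}[r]^2_{D_R}ds\le C(e^{15\Theta}+SR^n).
\]
Since $Sh=c_1$, for $\Theta\ge\Theta_0(c_1)$ Lemma~\ref{l_lin}\,(2) gives
\[
M\le Cc_1(M+|\psi|_2)+e^{-2\Theta}.
\]
Hence, if $c_1$ is small and $\Theta$ is large,
\begin{equation}\label{rem}
[z(s)]\le Cc_1e^{\gamma s}|\psi|_2,\qquad 0\le s\le S .
\end{equation}

\noindent\textbf{Step 3} (the main term). As $\kappa\ge\kappa_*/2$ for large $\Theta$, integration by parts and \eqref{psi2} show that
\[
\Big|\int\psi^2\cos(2\kappa y_1+2\phi)\,dy\Big|\le Ch|\psi|_2^2 .
\]
So $|\psi\cos(\kappa y_1+\phi)|_2\ge\frac12|\psi|_2$, and by Lemma~\ref{l_lin}\,(1) we have $[\psi W^0(s)]\ge ce^{\gamma s}|\psi|_2$ for $s\ge1$. Now we fix $c_1$ so small that the r.h.s.\ of \eqref{rem} is at most one half of this lower bound. Then for $s\in[S-1,S]$
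\[
[W(s)]_{D_R}\ge c\,[\psi W(s)]\ge c'e^{\gamma s}\ge c'e^{8\Theta}.
\]
For large $\Theta$ this contradicts \eqref{W_up}.
\end{proof}

\section{Upper bound for the energy of periodic solutions}\label{s_main}

In this section we prove Theorem~\ref{t_main}. Let $u$ be a stationary solution and $\Theta=\Theta_\nu$. Since $\EE\,\cE\le\eps\nu^{-1}$, we may assume that $\nu$ is less than a small absolute constant, and that
\begin{equation}\label{Th_small}
\Theta^{25}\le\nu^{-1/3}.
\end{equation}
Then $\Theta\ge\log(2/\nu)$ is large. We define $S$, $h$, $R$ by \eqref{par}, so that $S$ and $h^{-1}$ are of order $\Theta$, and $R$ is of order $\Theta^2$. We also set
\[
\delta=\Theta^{-10},\qquad A_0=(\Theta^{37}\nu^{-1})^{1/6}.
\]
Choose versions of $u(0,x)$ and $v(0,x)$ which are jointly measurable in $x$ and in the initial data, and consider the amplitude
\[
\am(x)=\big(2v^2(0,x)+u^4(0,x)\big)^{1/4}.
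\]
The theorem follows from a bound on its distribution.

\begin{proposition}\label{p_tail}
If $A_0\le A\le\nu^{-1/2}$, then
\[
\int_{\T^n}\PP\{A\le\am(x)<2A\}\,dx\le C(A_0/A)^6 .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1} (rescaling). For $x\in\T^n$, $y\in\R^n$ and $s\ge0$ let
\[
q(s,y)=A^{-1}u(s/A,\,x+y/A),\qquad\Xi(s,y)=A^{-2}\xi(s/A,\,x+y/A).
\]
Then $q_s=A^{-2}v$ and
\begin{equation}\label{q_eq}
q_{ss}+(A^{-2}-\Delta)(q+\mu q_s)+q^3=\p_s\Xi,\qquad\mu=\nu A .
\end{equation}
We have $A\ge\Theta^6$ and $\mu\le\nu^{1/2}$. Jointly with \eqref{Th_small} this implies that
\begin{equation}\label{small}
S\le A,\qquad A^{-1}\le h,\qquad A^{-2}\le\delta,\qquad\mu\le h .
\end{equation}
Let $\chi_R(y)$ be the multiple of $\chi(y/R)$ with unit integral, and write $\bar f=\int f\chi_R\,dy$. Denote by $\Gamma_x$ the event on which $A\le\am(x)<2A$ and
\begin{gather}
|\bar q(0)-q(0,0)|+|\bar q_s(0)-q_s(0,0)|\le\delta,\label{g1}\\
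\int_0^S\!\!\int_{D_R}\big(|\nabla q_s|^2+|\nabla q|^3\big)dy\,ds\le\delta^3,\label{g2}\\
\sup_{s\le S}|\bar\Xi(s)|\le\delta.\label{g3}
\end{gather}
We claim that
\begin{equation}\label{bad}
\int_{\T^n}\PP\{\text{one of \eqref{g1}--\eqref{g3} fails}\}\,dx\le C\Theta^{37}\nu^{-1}A^{-6}=C(A_0/A)^6 .
\end{equation}
Indeed, as functions of $x$, the two differences in \eqref{g1} satisfy
\[
\|\bar q(0)-q(0,0)\|_{L^3}\le RA^{-2}\|\nabla u(0)\|_{L^3},\qquad
\|\bar q_s(0)-q_s(0,0)\|\le RA^{-3}\|\nabla v(0)\| .
\]
By \eqref{diss} and Chebyshev's inequality, the contribution of \eqref{g1} to \eqref{bad} is at most $CR^3\delta^{-3}\nu^{-1}A^{-6}$. The integrand in \eqref{g2} equals $A^{-6}(|\nabla v|^2+|\nabla u|^3)$, evaluated at $(s/A,x+y/A)$. So by stationarity \eqref{g2} contributes at most $CSR^n\delta^{-3}\nu^{-1}A^{-6}$. Finally, $\bar\Xi$ is a multiple of a Brownian motion, and its variance at $s=S$ is at most $2^nB_0A^{-5}S\le CA^{-4}$. By Doob's inequality for third moments, \eqref{g3} contributes at most $C\delta^{-3}A^{-6}$. As $SR^3\delta^{-3}\le C\Theta^{37}$, the claim follows.

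Since $\nu^2\le\nu^{-1}A^{-6}$, it remains to show that
\begin{equation}\label{goal}
\PP(\Gamma_x)\le\nu^2\qquad\forall x .
\end{equation}

\noindent\textbf{Step 2} (the solution follows the ODE). On $\Gamma_x$ let $a\in[1,2)$ and $\theta\in[0,2T)$ be the coordinates \eqref{aa} of the point $(q,q_s)(0,0)$, and let $U(s)=aQ(as+\theta)$. We will prove that on $\Gamma_x$
\begin{equation}\label{shadow}
\sup_{s\le S}\big(\|q-U\|_{L^3(D_R)}+\|q-U\|_{L^6(D_R)}\big)\le C\Theta^{-2},\qquad\int_0^S[q]^2_{D_R}ds\le C\Theta^7 .
\end{equation}
In this step all norms are taken over $D_R$. By \eqref{g2} and H\"older's inequality,
\[
\sup_{s\le S}\|\nabla q\|_{L^2}^2\le C\int_0^S\big(\|\nabla q\|_{L^2}^2+\|\nabla q_s\|_{L^2}^2\big)ds\le C\Theta^{7/3}\delta^2 .
\]
The Sobolev--Poincar\'e inequality, rescaled from the unit ball, gives
\begin{equation}\label{SP}
\|f-\bar f\|_{L^m}\le CR\,\|\nabla f\|_{L^2},\qquad2\le m\le6 .
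\end{equation}
Therefore
\begin{equation}\label{osc}
\sup_{s\le S}\big(\|\nabla q\|_{L^2}+\|q-\bar q\|_{L^m}\big)\le C\Theta^4\delta,\qquad2\le m\le6 .
\end{equation}
Let $p=\bar q_s-\bar\Xi$. Integrating \eqref{q_eq} against $\chi_R$ we find that
\[
\bar q'=p+\bar\Xi,\qquad p'=-\bar q^{\,3}+e,
\]
where
\[
e=-\int\nabla(q+\mu q_s)\cdot\nabla\chi_R\,dy-A^{-2}(\bar q+\mu\bar q_s)-3\bar q\;\overline{(q-\bar q)^2}-\overline{(q-\bar q)^3}.
\]
Denote by $(\tilde a(s),\tilde\theta(s))$ the coordinates \eqref{aa} of $(\bar q,p)(s)$. By \eqref{g1}, at $s=0$ they are $C\delta$-close to $(a,\theta)$. As long as $\frac12\le\tilde a\le3$ we have
\[
|\tilde a'|+|\tilde\theta'-\tilde a|\le C(|e|+|\bar\Xi|)\le C\Theta^4\delta+C\|\nabla q_s\|_{L^2},
\]
where we used \eqref{small}, \eqref{g3}, \eqref{osc} and the bounds $\chi_R\le C$, $\|\nabla\chi_R\|_{L^2}\le C$. The integral of the r.h.s.\ over $[0,S]$ is at most $C\Theta^5\delta$, which is small. So $\tilde a$ stays in $[\frac12,3]$ for all $s\le S$, and
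\[
|\tilde a(s)-a|\le C\Theta^5\delta,\qquad|\tilde\theta(s)-\theta-as|\le C\Theta^6\delta .
\]
Thus $|\bar q-U|\le C\Theta^6\delta$ and $|\bar q|+|\bar q_s|\le C$. Since $1\le|D_R|^{1/3}\le C\Theta^2$ and $\Theta^8\delta=\Theta^{-2}$, the first estimate in \eqref{shadow} follows from here and \eqref{osc}. For the second we also apply \eqref{SP} to $q_s$, and use \eqref{g2} and the inequality $S|D_R|\le C\Theta^7$.
\smallskip

\noindent\textbf{Step 3} (resampling of the noise). To prove \eqref{goal} we condition on the initial data, which are independent of $\xi$. We may assume that $A\le\am(x)<2A$, as otherwise the conditional probability of $\Gamma_x$ is zero. Now $a$, $\theta$, $U$ and $G=G_{a,\theta}$ are non-random.

Let $j=\lceil\kappa_aA\rceil$ and $\kappa=j/A$. Then $|\kappa-\kappa_a|\le h$, and $1\le j\le1/\nu$ because $A\le\nu^{-1/2}$ and $\nu$ is small. By \eqref{Theta}, for one of the two vectors $k=(\pm j,0,\dots,0)$ we have $|b_k|\ge e^{-\Theta}$. The function $G_A(t)=A^{1/2}G(At)$ has unit norm in $L^2(\R_+)$. We write
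\[
\beta_k(t)=\tilde\beta_k(t)+\zeta\int_0^tG_A(t')\,dt',\qquad\zeta=\int_0^\infty G_A\,d\beta_k .
\]
The standard Gaussian variable $\zeta$ is uncorrelated with the process $\tilde\beta_k$. So it is independent of the $\sigma$-algebra $\mathcal G$ generated by $\tilde\beta_k$ and all $\beta_{k'}$, $k'\ne k$.

Let us replace $\zeta$ by an independent copy $\hat\zeta$, keeping the rest of the noise and the initial data. This does not change the law of the force. Denote by $\hat q$ the new rescaled solution, and by $\hat\Gamma_x$ the corresponding event. Given $\mathcal G$, the events $\Gamma_x$ and $\hat\Gamma_x$ are independent and equally probable. By Jensen's inequality,
\begin{equation}\label{jensen}
\PP(\Gamma_x)^2\le\EE\big(\PP(\Gamma_x\mid\mathcal G)^2\big)=\PP(\Gamma_x\cap\hat\Gamma_x).
\end{equation}
The difference $w=q-\hat q$ solves \eqref{w_eq} with a suitable $\phi$ and with
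\[
V=q^2+q\hat q+\hat q^2,\qquad\sigma=\sqrt2\,A^{-5/2}b_k(\zeta-\hat\zeta).
\]
On $\Gamma_x\cap\hat\Gamma_x$ both $q$ and $\hat q$ satisfy \eqref{shadow} with the same function $U$. Hence there
\[
\sup_{s\le S}\|V-3U^2\|_{L^3(D_R)}\le C\Theta^{-2}\le h,\qquad\int_0^S[w]^2_{D_R}ds\le C\Theta^7\le e^\Theta .
\]
In view of \eqref{small}, Proposition~\ref{p_inst} applies and gives $|\sigma|<e^{-7\Theta}$. Since $A^{5/2}\le\nu^{-5/4}\le e^{2\Theta}$, we conclude that $|\zeta-\hat\zeta|\le e^{-4\Theta}$ on $\Gamma_x\cap\hat\Gamma_x$. The probability of the last inequality is at most $e^{-4\Theta}\le\nu^4$. Now \eqref{goal} follows from \eqref{jensen} by averaging over the initial data.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_main}]
By \eqref{balance} it suffices to estimate $\EE\int\am^4dx$. Applying Proposition~\ref{p_tail} with $A=2^iA_0\le\nu^{-1/2}$, $i\ge0$, we get
\[
\EE\int_{\{\am\le\nu^{-1/2}\}}\am^4dx\le A_0^4+C\sum_{i\ge0}2^{-2i}A_0^4\le C\Theta^{25}\nu^{-2/3}.
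\]
For larger amplitudes the a priori estimates are enough. Indeed,
\[
\|\am^4\|_{L^1}\le4\cE,\qquad\|\am^4\|_{L^3}\le C\big(\|v\|_1^2+\|u^2\|_1^2\big).
\]
So by H\"older's inequality, \eqref{mom} and \eqref{diss},
\[
\EE\int\am^{16/3}dx\le\EE\big(\|\am^4\|_{L^1}^{5/6}\|\am^4\|_{L^3}^{1/2}\big)\le\big(\EE\|\am^4\|_{L^1}^{5/3}\big)^{1/2}\big(\EE\|\am^4\|_{L^3}\big)^{1/2}\le C\nu^{-4/3}.
\]
If $\am>\nu^{-1/2}$, then $\am^4\le\nu^{2/3}\am^{16/3}$. Thus this region contributes at most $C\nu^{-2/3}$, and \eqref{main} is proved. Under \eqref{nondeg} we have $\Theta_\nu\le C\nu^{-\alpha}$, which gives the last assertion.
\end{proof}

\section{Upper bound for the energy of odd solutions}\label{s_odd}

Here we prove Theorem~\ref{t_odd}. To see how the argument is related to that of \cite{HK}, consider a family $u=a(x)Q(a(x)t+\theta(x))$ of solutions for $u_{tt}+u^3=0$. For it
\[
v\,\p_1u=t\,a^3Q'^2\,\p_1a+O(1).
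\]
So the drift of the phases makes the momentum density grow linearly, unless $\p_1a=0$. In a stationary regime the mean momentum cannot grow, while the amplitude of an odd solution vanishes at $x_1=0$. The following computation makes this conflict quantitative.

\begin{proof}[Proof of Theorem~\ref{t_odd}]
Let $g(x_1)$ be a smooth periodic function. We apply It\^o's formula to $\lan P_Nv,g\,\p_1u\ran$ and take the expectation. Lemma~\ref{l_apr} allows us to send $N\to\infty$, and we obtain
\[
\EE\lan v,g\,\p_1v\ran-\EE\lan Lu+u^3+\nu Lv,\,g\,\p_1u\ran=0 .
\]
After integration by parts this becomes
\begin{equation}\label{momentum}
\EE\int g'\,\Sigma\,dx=-\nu\,\EE\lan Lv,g\,\p_1u\ran,
\end{equation}
where
\[
\Sigma=\tfrac12v^2+(\p_1u)^2-\tfrac12|\nabla u|^2-\tfrac12u^2-\tfrac14u^4 .
\]
For $r\in(0,1]$ take a smooth periodic function $\rho(x_1)$ with mean value one, supported by the layer $\Lambda=\{|x_1|\le r\}\subset\T^n$ and such that $0\le\rho\le C/r$. Choose $g$ with $g'=1-\rho$ and $|g|\le C$. Then $\|g\,\p_1u\|_1\le Cr^{-1}\|u\|_2$, so by \eqref{diss} the r.h.s.\ of \eqref{momentum} is at most $C/r$. Due to \eqref{virial},
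\[
\EE\int\Sigma\,dx=\EE\|\p_1u\|^2+\tfrac14\EE\int u^4dx .
\]
Therefore
\[
\EE\int u^4dx\le\frac Cr+\frac Cr\,\EE\int_\Lambda\big(v^2+|\nabla u|^2\big)dx .
\]
As $v$ is odd in $x_1$, Poincar\'e's inequality gives $\int_\Lambda v^2dx\le Cr^2\|v\|_1^2$. By H\"older's inequality, $\int_\Lambda|\nabla u|^2dx\le Cr^{1/3}\big(\int|\nabla u|^3dx\big)^{2/3}$. Using \eqref{diss} once more, we arrive at
\[
\EE\int u^4dx\le C\big(r^{-1}+r\nu^{-1}+r^{-2/3}\nu^{-2/3}\big).
\]
For $r=\nu^{1/5}$ the r.h.s.\ is at most $C\nu^{-4/5}$. Then $\EE\|u\|^2\le C\nu^{-2/5}$, while $\EE\|\nabla u\|^2\le C\nu^{-2/3}$ by \eqref{diss}. Now \eqref{balance} and \eqref{virial} imply the assertion.
\end{proof}

\section{Flux laws and growth of the energy}\label{s_flux}

\begin{proof}[Proof of Corollary~\ref{c_flux}]
By \eqref{balance}, $l_\nu^2=\nu\EE\|v\|^2/\eps\le2\nu\,\EE\,\cE/\eps$. So Theorems~\ref{t_main} and~\ref{t_odd} give $l_\nu\le C\nu^\varkappa$. Summing \eqref{mode} over $|k|\le N$ we get
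\[
\eps-\Pi(N)=\tfrac12\sum_{|k|>N}b_k^2+\nu\,\EE\|P_Nv\|_1^2 .
\]
The r.h.s.\ lies between $0$ and $\frac12B_1N^{-2}+2\eps N^2l_\nu^2$, which proves \eqref{flux}.

The sum of \eqref{mode} over all $k$ shows that $\EE\lan u^3,v\ran=0$. Averaging of the shifts of a function over $D_l$ multiplies $\varphi_k$ by the number $m_k=|D_l|^{-1}\int_{D_l}\cos(k\cdot z)\,dz$. For $l\le1$ these numbers satisfy
\[
|1-m_k|\le\tfrac12l^2|k|^2,\qquad|m_k|\le C(1+l|k|)^{-1}\le Cl^{-1}\lambda_k^{-1/2}.
\]
Opening the brackets in the definition of $\cS$ and using \eqref{mode} we find that
\[
\cS(l)=-2\sum_km_k\,\EE\,v_k(u^3)_k=-\sum_km_kb_k^2+2\nu\sum_km_k\lambda_k\EE v_k^2 .
\]
Hence
\[
|\cS(l)+2\eps|\le\tfrac12B_1l^2+C\nu l^{-1}\big(\EE\|v\|^2\;\EE\|v\|_1^2\big)^{1/2}=\tfrac12B_1l^2+C\eps\,l_\nu/l,
\]
and \eqref{law} follows. Finally, by H\"older's inequality $\EE\|v\|_1^2\le(\EE\|v\|^2)^{1-1/m}(\EE\|v\|_m^2)^{1/m}$. That is, $\EE\|v\|_m^2\ge\eps\nu^{-1}l_\nu^{-2(m-1)}$, where the l.h.s.\ may be infinite.
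\end{proof}

\begin{proof}[Proof of Proposition~\ref{p_low}]
Assume that $\EE\,\cE\le K$ for stationary solutions $X^j=(u^j,v^j)$ with viscosities $\nu_j\to0$. The functional $\cE$ is lower semicontinuous on $\cX'=H^0\times H^{-1}$, and its sublevel sets are compact there. By the Prokhorov and Skorokhod theorems we may assume that $X^j(0)\to X(0)$ in $\cX'$ a.s., where $\EE\,\cE(X(0))\le K$. We drive all the equations by the same force, independent of these initial data.

Let $X(t)=(u,v)(t)$ be the solution of \eqref{eq} with $\nu=0$ which starts from $X(0)$. The identity \eqref{energy} holds for it with $\nu=0$. So it is global and $\EE\,\cE(X(t))\ge\eps t$.

Fix $t>K/\eps$. By \eqref{energy} and Doob's inequality, the suprema over $[0,t]$ of the energies of $X^j$ and $X$ are bounded in probability, uniformly in $j$. The linear Klein--Gordon group is unitary in $\cX'$. Since $L^{6/5}\subset H^{-1}$, we have
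\[
\|(u^j)^3-u^3\|_{-1}\le C\big(\|u^j\|_1^2+\|u\|_1^2\big)\|u^j-u\|,
\]
while $\EE\int_0^t\|\nu_jLv^j\|_{-1}ds\le t(\eps\nu_j)^{1/2}$ by \eqref{balance}. Gronwall's inequality now shows that $X^j(t)\to X(t)$ in $\cX'$ in probability. Then $\EE\,\cE(X(t))\le K$ by Fatou's lemma, which is a contradiction.
\end{proof}

\appendix
\section{Some estimates for the Lam\'e equation}\label{app}

We use the oscillation theorem for Hill's equation $z''+(\lambda+V(s))z=0$ with a real continuous $T$-periodic potential, see \cite[Theorems 2.3.1 and 3.1.2]{East}. It says that the values of $\lambda$ for which there is a non-zero $T$-periodic solution, counted with multiplicity, form a sequence $\lambda^0<\lambda^1\le\lambda^2<\lambda^3\le\lambda^4<\dots$. The periodic solution for $\lambda^0$ has no zeros, and those for $\lambda^{2i-1}$ and $\lambda^{2i}$ have exactly $2i$ zeros in $[0,T)$. For $\lambda^{2i-1}<\lambda<\lambda^{2i}$ the trace of the monodromy matrix is greater than $2$.

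\begin{proof}[Proof of Lemma~\ref{l_lame}]
Let $\vartheta$ solve $\vartheta'=\big((1+\cos^2\vartheta)/2\big)^{1/2}$, $\vartheta(0)=0$. Then $\vartheta''=-\frac14\sin2\vartheta$, $Q=\cos\vartheta$ and $\vartheta(s+T)=\vartheta(s)+\pi$. Differentiation gives
\[
(\sin2\vartheta)''=-\big(\tfrac32+3Q^2\big)\sin2\vartheta,\qquad(Q^2)''=1-3Q^4 .
\]
So $\sin2\vartheta$ solves \eqref{lame} with $\kappa^2=3/2$, and $Q^2-3^{-1/2}$ solves it with $\kappa^2=\sqrt3$. Both functions are $T$-periodic and have two zeros in $[0,T)$. Hence $\lambda^1=3/2$, $\lambda^2=\sqrt3$, and $\gamma(\kappa)>0$ for $3/2<\kappa^2<\sqrt3$.

The function $\gamma$ is continuous. For solutions of \eqref{lame} with $\kappa>0$ we have $(z'^2+\kappa^2z^2)'\le3\kappa^{-1}(z'^2+\kappa^2z^2)$, so $\gamma(\kappa)\to0$ as $\kappa\to\infty$. Finally, $\gamma(0)=0$, since for $\kappa=0$ there is the antiperiodic solution $Q'$ and the monodromy matrix has determinant one.
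\end{proof}

\begin{proof}[Proof of Lemma~\ref{l_lin}]
Let $\kappa_0=\max(1,2\kappa_*,12/\gamma_*)$. For $\kappa\le\kappa_0$ the monodromy matrices $M$ of \eqref{lame} are uniformly bounded and have eigenvalues $\rho^{\pm1}$, where $1\le|\rho|\le\rho_*:=e^{\gamma_*T}$. By the Cayley--Hamilton theorem,
\[
M^i=d_iM-d_{i-1}I,\qquad d_i=\rho^{i-1}+\rho^{i-3}+\dots+\rho^{1-i},\quad d_0=0 .
\]
The functions $r^m+r^{-m}$ do not decrease for $r\ge1$, and $\rho_*>1$. So $|d_i|\le\rho_*^{i-1}+\dots+\rho_*^{1-i}\le C\rho_*^i$. After the change of time $s\mapsto as+\theta$ we see that the propagator $\Phi(s,s')$ of the equation $z''+(\kappa^2+3U^2)z=0$ satisfies
\begin{equation}\label{prop}
\|\Phi(s,s')\|\le Ce^{\gamma(s-s')},\qquad s\ge s',\quad0\le\kappa\le\kappa_0 .
\end{equation}

(1) Let $Y_*\ne0$ be a real solution of \eqref{lame} with $\kappa=\kappa_*$ such that $Y_*(s+T)=\pm\rho_*^{-1}Y_*(s)$. Then $Y(s)=Y_*(as+\theta)$ solves $Y''+(\kappa_a^2+3U^2)Y=0$, and $|Y|+|Y'|\le Ce^{-\gamma s}$ for $s\ge0$. By compactness, $\|Y\|_{L^2(0,1)}\ge c$ for all $a$ and $\theta$. We set
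\[
G=\mathbb I_{[0,1]}\,Y/\|Y\|_{L^2(0,1)} .
\]
The upper bound for $Z$ follows from \eqref{prop}. Since $(Z'Y-ZY')'=GY$, for $s\ge1$ we have $Z'Y-ZY'=\|Y\|_{L^2(0,1)}\ge c$. This gives the lower bound.
\smallskip

(2) Take the Fourier transform in $y$, with the dual variable $\omega$, and let $\kappa=|\omega|$. Then
\[
\hat z''+(\kappa^2+3U^2)\hat z+\mu\kappa^2\hat z'=\hat f+i\mu\,\omega\cdot\hat g .
\]
If $\kappa\le\kappa_0$, we move the term $\mu\kappa^2\hat z'$ to the r.h.s. As $\mu\kappa^2S\le\kappa_0^2$, Duhamel's formula, \eqref{prop} and Gronwall's inequality give
\[
e^{-\gamma s}\big(|\hat z|+|\hat z'|\big)(s)\le C\int_0^Se^{-\gamma s'}\big(|\hat f|+|\hat g|\big)ds' .
\]
If $\kappa>\kappa_0$, we consider $J=|\hat z'|^2+\kappa^2|\hat z|^2$. Since $3U^2\le12$ and $12/\kappa\le\gamma_*\le\gamma$,
\[
J'\le\frac{12}\kappa J-2\mu\kappa^2|\hat z'|^2+2|\hat z'|\big(|\hat f|+\mu\kappa|\hat g|\big)\le2\gamma J+C\big(|\hat f|^2+|\hat g|^2\big).
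\]
So in both cases, for $s\le S$,
\[
e^{-2\gamma s}\big((1+\kappa^2)|\hat z|^2+|\hat z'|^2\big)(s)\le CS\int_0^Se^{-2\gamma s'}\big(|\hat f|^2+|\hat g|^2\big)ds' .
\]
It remains to integrate in $\omega$.
\end{proof}

\end{document}
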